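\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
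\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{First-order deformations of rational and of simple affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H^2_{1/2}(V,V)=0$ for every rational, $C_2$-cofinite vertex operator algebra $V$ of CFT type. This settles the deformation rigidity conjecture for strongly rational vertex operator algebras. A first-order deformation gives a trace cocycle on the Tate curve. We differentiate this cocycle with respect to the Eisenstein series $E_2$, bound the denominators of the result by a finiteness theorem, and obtain a splitting of the deformation from its constant term. As a consequence, every such $V$ is defined over a number field. We also show that a first-order deformation of a simple, strongly finitely generated vertex algebra is determined by the singular operator products of the generators. From this we deduce the conjecture of Linshaw and Qi that $L_k(\g)$ is rigid whenever $L_k(\g)\neq V^k(\g)$.
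\end{abstract}

\maketitle

\section{Introduction}

A basic principle of deformation theory is that semisimple objects do not deform. Finite-dimensional semisimple associative algebras and Lie algebras over $\C$ have vanishing second cohomology, so they are isolated in their moduli and are defined over number fields. Their counterparts among vertex operator algebras (VOAs) are the rational, $C_2$-cofinite ones. Physicists have long expected these to be isolated too, and Huang turned the expectation into a conjecture. Following \cite{LQ}, we call it the deformation rigidity conjecture.

By work of Huang \cite{H1,H2}, the first-order deformations of a grading-restricted vertex algebra $V$ are classified by a cohomology group $H^2_{1/2}(V,V)$. Kovalchuk and Qi \cite{KQ} described this group when $V$ is freely generated by finitely many elements of positive weight. Their main theorem represents each class by finitely many singular terms on the generators, subject to a commutator condition. Its proof needs a PBW basis, and they left open the case where the generators satisfy relations. This case contains all the nontrivial rational, $C_2$-cofinite VOAs.

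Several families with relations have been treated since. Linshaw and Qi \cite{LQ} proved that the simple affine VOA $L_k(\g)$ is rigid when $k$ is a positive integer, and that $L_{-4/3}(\mathfrak{sl}_2)$ is rigid. They conjectured that $L_k(\g)$ is rigid whenever it differs from the universal affine vertex algebra $V^k(\g)$. Butson and Nair \cite{BN} proved rigidity of the boundary Virasoro minimal models. Popov and Rastelli \cite{PR} proved it for all Virasoro minimal models, and for $L_k(\mathfrak{sl}_2)$ at all admissible levels.

This paper proves both conjectures. The main result (Theorem \ref{main}) is that
$$H^2_{1/2}(V,V)=0\quad\text{for every rational, $C_2$-cofinite VOA $V$ of CFT type.}$$
Neither unitarity nor self-duality is assumed, and no knowledge of the relations in $V$ is needed. It follows that every such $V$ is defined over a number field, and that there are only countably many of them as graded vertex algebras (Corollary \ref{number-field}). Outside the rational case, we extend the reduction to singular parts in \cite{KQ} to all simple, strongly finitely generated vertex algebras (Theorem \ref{singular}). We then show (Theorem \ref{affine}) that
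$$H^2_{1/2}(L_k(\g),L_k(\g))=0\quad\text{for all simple $\g$ and all $k\in\C$ with } L_k(\g)\neq V^k(\g).$$

The idea of the main proof is visible for a finite-dimensional commutative algebra $V$ with a deformed product $ab+t\mu(a)b$. The formula $a\mapsto(b\mapsto\tr\mu(a)b)$ defines a derivation from the deformed algebra to $V^*$ that sends $t$ to the trace form. If $V$ is semisimple, one can map the trace form to $1$, and the resulting derivation splits the deformation. For a VOA, the analogous trace is a cocycle in the chiral complex \cite{BD} of an elliptic curve. It was constructed by van Ekeren and Heluani \cite{EH}. It does not give the derivation we need, because it detects $t$ along the wrong cycle of the torus.

We repair this in three steps. First, the complex is defined over $\C[E_4,E_6]$, while the choice of a cycle involves $E_2$. Differentiating the trace with respect to $E_2$ therefore gives another cocycle, and this one detects $t$ along the right cycle. Second, the new cocycle may have poles of unbounded order at $q=0$. We bound them by a finiteness theorem for the complex in degree one (Theorem \ref{finite}). Finiteness of this kind was proved in \cite{EH} under an additional hypothesis, that a certain differential ideal of relations is finitely generated. Here the conformal vector replaces that hypothesis. Third, the coefficient of $q^0$ is a cocycle on the cylinder, and we convert it into a derivation using Li's regular representation \cite{L1}. All traces are formal series in $q$, so their convergence is never needed.

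The paper is organized as follows. Section 2 collects the preliminaries. Section 3 treats singular parts for simple vertex algebras. Section 4 proves the finiteness theorem. Section 5 constructs the cocycle on the cylinder. Section 6 constructs the splitting and concludes the proof of the main theorem. Section 7 discusses examples and proves the conjecture on $L_k(\g)$.

\section{Preliminaries}

\subsection{Conventions}
All vertex algebras $B=\coprod_{n\in\N}B_{(n)}$ are complex and $\N$-graded. We write $Y(a,x)=\sum a_nx^{-n-1}$, and denote the translation operator by $D$ and the grading operator by $\dd$. Weight spaces are assumed finite-dimensional only for VOAs and for grading-restricted vertex algebras. \emph{Module} always means weak module. We put $C_n(B)=\mathrm{span}\{a_{-n}b: a,b\in B\}$.

A VOA $V$ is of \emph{CFT type} if $V_{(0)}=\C\one$. Then $D$ is injective on $V_{(n)}$ for $n>0$, so $V$ is the direct sum of $\C\one$ and a free $\C[D]$-module. We call $V$ \emph{regular} if it is rational, $C_2$-cofinite and of CFT type. We use two published theorems about a regular $V$.
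\begin{enumerate}[leftmargin=*,label=(F\arabic*)]
\item Every $V$-module is a direct sum of irreducible ordinary modules \cite{ABD}. In particular $V$ is simple, and $L(0)$ is diagonalizable on every $V$-module.
\item For every $n\geq2$, the space $V/C_n(V)$ is finite-dimensional \cite{GN}.
\end{enumerate}

A Lie conformal algebra $L$ has a universal enveloping vertex algebra $P(L)\supset L$, whose modules are the smooth modules of the Lie algebra of modes of $L$ \cite{P}. If $L$ is free over $\C[D]$, then a basis of $L$ freely generates $P(L)$. An element has \emph{length} at most $l$ if it lies in the span of the vectors $a^{(1)}_{-1}\cdots a^{(k)}_{-1}\one$ with $k\leq l$ and $a^{(i)}\in L$. Every element has finite length. For $a\in L$ and $j\geq0$, the operator $a_j$ does not increase length.

We also use the following consequence of the vanishing of Lie algebra homology of free modules. If $M$ is free over $U(\fa)$ for a Lie algebra $\fa$, then the kernel of $\fa\otimes M\to M$ is spanned by the elements
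\begin{equation}\label{CE}
[x,y]\otimes b-x\otimes yb+y\otimes xb .
\end{equation}

\subsection{First-order deformations}
A first-order deformation of a grading-restricted vertex algebra $V$ is a graded vertex algebra structure $Y^t=Y+tY_1$ over $\C[t]/(t^2)$ on
$$A=V\oplus tV,$$
with the same vacuum. It is \emph{trivial} if it is isomorphic to the one with $Y_1=0$ by a graded $\C[t]/(t^2)$-linear map that is the identity modulo $t$. Equivalently, $tA$ has a complement that is a graded vertex subalgebra over $\C$. The space of all $Y_1$ modulo the trivial ones is $H^2_{1/2}(V,V)$; see \cite{H2} and \cite[Section 2]{KQ}. We call $V$ \emph{rigid} if this space is zero.

We regard $A$ as a vertex algebra over $\C$, write $t$ for the vector $t\one$, and denote the projection $A\to V$ by $a\mapsto\bar a$.

\begin{lemma}\label{criterion}
Suppose that a linear map $\eta:A\to V$ satisfies $\eta(t)=\one$ and
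$$\eta(a_kb)=\bar a_k\eta(b)+\eta(a)_k\bar b\qquad(a,b\in A,\ k\in\Z).$$
Then $A$ is trivial.
\end{lemma}
\begin{proof}
The weight-preserving component of $\eta$ has the same properties, so we may assume that $\eta$ preserves weights. We have $\eta(\one)=0$ and $\eta(ta)=\bar a$. Hence $\ker\eta$ is a graded subalgebra complementary to $tA$.
\end{proof}

\begin{lemma}\label{omega}
If $V$ is a VOA, then its conformal vector has a lift $\tilde\omega\in A_{(2)}$ with $\tilde\omega_0=D$.
\end{lemma}
\begin{proof}
Take any lift $c\in A_{(2)}$ and put $\alpha=c_0-D$. Both $\alpha$ and $c_1-\dd$ map $A$ into $tA$ and kill $tA$. Hence $[c_1,\alpha]=[\dd,\alpha]=\alpha$. Since $[c_1,D]=c_0$, we get $[c_1,c_0]=c_0+\alpha$. The commutator formula gives $[c_1,c_0]=(c_0c)_1+(c_1c)_0$ and $[c_0,c_1]=(c_0c)_1$. Thus $(c_1c)_0=2c_0+2\alpha$, and $\tilde\omega=2c-\frac12c_1c$ is as required.
\end{proof}

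\begin{lemma}\label{projective}
If $V$ is regular, then $A$ is projective in the category of $A$-modules.
\end{lemma}
\begin{proof}
We must split an extension $0\to W\to E\to A\to0$. By treating first $W/tW$ and then $tW$, we may assume that $tW=0$. Since $A$ is free over $\C[t]/(t^2)$, we then have $W\cap tE=0$. So $W$ embeds in the $V$-module $E/tE$. By (F1) there is a retraction $E/tE\to W$, and it splits the extension.
\end{proof}

\subsection{Rational functions and the regular representation}
Following Zhu \cite{Zhu}, put
$$Y[a,u]=Y(e^{u\dd}a,e^u-1)=\sum_{j\in\Z}a[j]u^{-j-1},\qquad a[f]=\Res_uf(u)Y[a,u].$$
This defines a second vertex algebra structure, with translation operator $D+\dd$. The same formula turns modules for the first structure into modules for the second. For homogeneous $a$, the operator $a[j]-a_j$ is a combination of the $a_i$ with $i>j$.

Throughout the paper $z=e^u$ and $w=e^v$, and $f'$ means $df/du$. Set
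$$\cR_1=\C[z^{\pm1},(z-1)^{-1}],\qquad \cR_2=(\cR_1\otimes\cR_1)[(z-w)^{-1}].$$
For $m\geq1$, let $\cR^{(m)}\subset\cR_1$ consist of the functions vanishing to order at least $m$ at both $z=0$ and $z=\infty$. It is closed under products and under $d/du$, and it has the basis $z^m(z-1)^{-k}$, $k\geq2m$.

\begin{defn}
Let $M$ be a module over a vertex algebra $B$. We denote by $\cD(M)$ the space of all $\mu\in M^*$ with the following property: for each $r\in B$ there is an $m$ such that $\mu(r[f]M)=0$ for all $f\in\cR^{(m)}$.
\end{defn}

A Laurent series $\phi$ in $z-1$ satisfies $\Res_{z=1}f\phi\,dz/z=0$ for all $f\in\cR^{(m)}$ if and only if it is the expansion of an element of $\cR_1$ with poles of order less than $m$ at $0$ and $\infty$. Indeed, one implication is the residue theorem. If we bound the pole order at $1$ by $k\geq 0$, then both conditions define spaces of dimension $k+2m-1$. Hence $\mu\in\cD(M)$ means that each $\mu(Y(r,z-1)b)$ is the expansion of a function $R_\mu(r,b;z)\in\cR_1$ whose pole orders at $0$ and $\infty$ are bounded independently of $b$.

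The next construction is due to Li \cite{L1}. We include a proof because we need it without a conformal vector.

\begin{lemma}\label{regular-rep}
Define $(Y(r,z)\mu)(b)$ to be the expansion of $R_\mu(r,b;z)$ at $z=0$. This makes $\cD(M)$ a $B$-module.
\end{lemma}
\begin{proof}
The truncation and vacuum axioms are clear. Let $r,s\in B$ be mutually local of order $k$. The series
$$(z-w)^k\mu\big(Y(r,z-1)Y(s,w-1)b\big)$$
does not depend on the order of the two operators, so its powers of $z-1$ and of $w-1$ are bounded below. Its coefficients with respect to either variable are rational functions of the other variable with bounded poles, so they span a finite-dimensional space. The series is therefore the expansion of an element of $\cR_1\otimes\cR_1$, with pole orders at $0$ and $\infty$ bounded independently of $b$. Divide by $(z-w)^k$ to get $R(z,w)\in\cR_2$.

The Laurent coefficients of $R$ at $z=1$ are the functions $R_\mu(s,r_jb;w)$. Expanding them at $w=0$ shows that $s_n\mu\in\cD(M)$, and that $(Y(r,z)Y(s,w)\mu)(b)$ is the expansion of $R$ in $|w|<|z|<1$. By symmetry, the product in the other order is the expansion in $|z|<|w|<1$. By associativity in $M$, the Laurent coefficients of $R$ at $z=w$ are the functions $R_\mu(r_js,b;w)$. The Jacobi identity now follows from the residue theorem.
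\end{proof}

\section{Singular parts for simple vertex algebras}

Let $S$ be a set of homogeneous elements of positive weight in a vertex algebra. A \emph{word} is a vector $s^{(1)}_{n_1}\cdots s^{(p)}_{n_p}\one$ with $s^{(i)}\in S$. It is a \emph{monomial} if all $n_i$ are negative. The following lemma is the usual filtration argument (compare \cite{L2}), with attention to the field of scalars.

\begin{lemma}\label{closure}
Let $K\subset\C$ be a subfield, and let $W$ be the $K$-span of the monomials. If $s_js'\in W$ for all $s,s'\in S$ and $j\geq0$, then $W$ contains all words and is closed under all products.
\end{lemma}
\begin{proof}
Call $\sum\wt s^{(i)}$ the height of a word. The height of a monomial is at most its weight. So $s_js'$ is a combination of monomials of height less than $\wt s+\wt s'$. By the iterate formula, a mode of a monomial acts on a given vector as a finite integral combination of products of modes of its letters. The commutator formula now shows that exchanging two adjacent modes changes a word by a $K$-combination of words of smaller height. Moving the nonnegative modes to the right and inducting on the height, we find that every word lies in $W$. The iterate formula then gives closure under products.
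\end{proof}

Let $V$ be grading-restricted and strongly generated by a finite set $S$ as above. For $s,s'\in S$ and $0\leq j<\wt s+\wt s'$, fix an expression
\begin{equation}\label{OPE}
s_js'=p_{s,s',j}
\end{equation}
of the left side as a linear combination of monomials of the same weight. If we evaluate $s_js'-p_{s,s',j}$ in a deformation $A$, using $S\subset V\subset A$, we obtain $tM_j(s,s')$ for a vector $M_j(s,s')\in V$ of that weight.

\begin{thm}\label{singular}
Assume that $V$ has no graded ideals other than $0$ and $V$.
\begin{enumerate}[leftmargin=*]
\item A first-order deformation $A$ is trivial if and only if the elements of $S$ have homogeneous lifts to $A$ that satisfy \eqref{OPE}.
\item The class of $Y_1$ in $H^2_{1/2}(V,V)$ is determined by the finitely many vectors $M_j(s,s')$. In particular, $H^2_{1/2}(V,V)$ is finite-dimensional.
\end{enumerate}
\end{thm}
\begin{proof}
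A trivial deformation clearly has such lifts. For the converse we follow the argument given for $L_k(\g)$ in \cite[Theorem 3.1]{LQ}. By Lemma \ref{closure}, the $\C$-span $W$ of the monomials in the lifts is a graded subalgebra of $A$. It maps onto $V$, and $W_{(0)}=\C\one$. Hence $\{b\in V:tb\in W\}$ is a graded ideal that does not contain $\one$, so it is zero. Thus $W$ is a complement to $tA$, which proves (1). The vectors $M_j(s,s')$ depend linearly on $Y_1$, so (2) follows from (1).
\end{proof}

\section{Chains on cubic curves and the finiteness theorem}

In Sections 4--6, $V$ is a regular VOA and $A$ is a first-order deformation of $V$.

\subsection{The chains}
We need two systems of functions. Each consists of a ring $F_1$ of Laurent series in $u$ and a ring $F_2$ of series in $u,v$ with poles along $u=0$, $v=0$ and $u=v$.

The \emph{elliptic} system is defined over $\cO=\C[E_4,E_6]\subset\C[[q]]$. Let $\wp$ and $\zeta$ be the Weierstrass functions of the lattice generated by $2\pi i$ and $\log q$. Their Laurent coefficients lie in $\cO$. Put $F_1^e=\cO[\wp,\wp']$. It has an $\cO$-basis consisting of $1$ and the derivatives $\wp^{(j)}$, $j\geq0$. Let $F_2^e$ be the ring generated by $f(u),f(v),f(u-v)$ for $f\in F_1^e$, and by
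$$Z^e=\zeta(u-v)-\zeta(u)+\zeta(v).$$
The \emph{cuspidal} system $(F_1^c,F_2^c)$ is defined over $\C$ in the same way, with $u^{-2}$ and $u^{-1}$ in place of $\wp$ and $\zeta$. Thus
$$F_1^c=\C\oplus F^+,\qquad F^+=u^{-2}\C[u^{-1}],\qquad Z^c=(u-v)^{-1}-u^{-1}+v^{-1}.$$
In both systems the elements of $F_1$ have zero residue. Every $g\in F_2$ has three expansions
\begin{equation}\label{expansions}
\sum_jg^0_j(v)(u-v)^j,\qquad\sum_jg^1_j(u)v^j,\qquad\sum_jg^2_j(v)u^j ,
\end{equation}
and all their coefficients lie in $F_1$, as one sees on the generators.

\begin{defn}
For $B=A$ or $B=V$, let $C^c(B)$ be the quotient of $B\otimes F_1^c\otimes V$ by the span of the elements
\begin{align}
&\one\otimes f\otimes b,\tag{R1}\\
&Da\otimes f\otimes b+a\otimes f'\otimes b,\tag{R2}\\
&\sum_j\Big(a_jc\otimes g^0_j\otimes b-a\otimes g^1_j\otimes\bar c_jb+c\otimes g^2_j\otimes\bar a_jb\Big),\tag{R3}
\end{align}
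where $a,c\in B$, $b\in V$, $f\in F^c_1$ and $g\in F^c_2$. Define $\partial:C^c(B)\to V$ by
$$\partial(a\otimes f\otimes b)=\Res_uf(u)Y(\bar a,u)b.$$
Define the $\cO$-module $C^e(A)$ and the map $\partial:C^e(A)\to\cO\otimes V$ by the same formulas, using the elliptic system, the products $a[j]$ in place of $a_j$, and $D+\dd$ in place of $D$.
\end{defn}

The map $\partial$ kills (R3) by the Jacobi identity. These spaces are a variant of the degree one part of the complexes in \cite{EH}. We grade $C^c(B)$ by
$$\deg(a\otimes u^n\otimes b)=\wt a+\wt b-n-1 .$$
Then $\partial$ preserves degrees, and the chains of bounded degree form a finite-dimensional space.

\begin{thm}\label{finite}
The map $\partial:C^c(A)\to V$ is bijective in all sufficiently large degrees.
\end{thm}

Surjectivity follows from $C_2$-cofiniteness. We prove injectivity through four lemmas.

\subsection{Reduction to finitely many modes}
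Let $C^+$ be the image of $V\otimes F^+\otimes V$ in $C^c(V)$.

\begin{lemma}\label{reduce}
The maps $C^c(A)\to C^c(V)\leftarrow C^+$ are bijective in all sufficiently large degrees.
\end{lemma}
\begin{proof}
The first map is surjective, and its kernel is spanned by the chains $ta\otimes f\otimes b$. By (R3) with $c=t$ and $g=f(v)Z^c$, the kernel is already spanned by the chains $t\otimes f\otimes b$. By (R2) we may take $f=1$ or $f=u^{-2}$. By (R3) with $c=t$ and $g=u^{-2}f(v)$, such a chain vanishes when $b\in C_2(V)$. So the kernel is finite-dimensional.

The space $C^c(V)/C^+$ is spanned by the chains $a\otimes1\otimes b$. By (R3) with $g=v^{-2}$ and with $g=(u-v)^{-2}$, such a chain lies in $C^+$ when $b$ or $a$ lies in $C_2(V)$. So this space is finite-dimensional too.
\end{proof}

Let $\mathfrak L$ be the Lie algebra of formal modes $a_n$ of $V$, regarded as a Lie conformal algebra. Let $\n\subset\mathfrak L$ be the subalgebra spanned by the $a_n$ with $n\leq-2$. Since $V/\C\one$ is free over $\C[D]$, the quotient of $V\otimes F^+\otimes V$ by (R1) and (R2) is $\n\otimes V$. Relation (R3) for $g=u^kv^n$ with $k,n\leq-2$ says that the elements \eqref{CE} of $\n\otimes V$ vanish in $C^+$.

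For $n\leq-2$, consider also
$$g=v^n\big((u-v)^{-1}-u^{-1}\big)=v^nZ^c-v^{n-1}\in F_2^c .$$
All coefficients of its three expansions lie in $F^+$, and (R3) becomes
\begin{equation}\label{composite}
a_{-1}c\otimes u^n\otimes b=\sum_j\big(a\otimes g^1_j\otimes c_jb-c\otimes g^2_j\otimes a_jb\big)-\sum_{j\geq0}a_jc\otimes g^0_j\otimes b .
\end{equation}

\begin{lemma}\label{few-modes}
There are finitely many homogeneous $x_1,\dots,x_e\in\n$ such that $C^+=\sum_lx_l\otimes V$.
\end{lemma}
\begin{proof}
Choose $N_1\geq2$ such that $V_{(N)}\subset C_2(V)$ for $N>N_1$. A vector of weight $N>N_1$ is a sum of vectors $Da$ and of vectors $a_{-1}c$ with $\wt a,\wt c<N$. By (R2), \eqref{composite} and induction on the weight, $C^+$ is spanned by the chains $a_n\otimes b$ with $\wt a\leq N_1$.

Let the $x_l$ span the modes $a_n$ with $\wt a\leq N_1$ and $-2N_1-2\leq n\leq-2$. By \eqref{CE}, the set of $x\in\n$ with $x\otimes V\subset\sum_lx_l\otimes V$ is a Lie subalgebra. It contains $\omega_{-2}$, where $\omega$ is the conformal vector. We have
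$$[\omega_{-2},a_n]=(2-n-2\wt a)\,a_{n-3}+\sum_{i\geq2}\binom{-2}{i}(\omega_ia)_{n-2-i}.$$
The first coefficient is nonzero when $\wt a\leq N_1$ and $n\leq-2N_1$, and $\wt\omega_ia<\wt a$ for $i\geq2$. By induction on $\wt a$ and then on $-n$, the subalgebra contains all $a_n$ with $\wt a\leq N_1$ and $n\leq-2$.
\end{proof}

\subsection{The enveloping algebra}
Let $U=U(\mathfrak L)/(\one_{-1}-1)$. Let $P$ be the quotient of $P(V)$ in which $\one\in V$ is identified with the vacuum. Then $P$ is a VOA with conformal vector $\omega$, and its modules are the smooth $U$-modules. Let $\pi:P\to V$ be the canonical surjection, and put $I=\ker\pi$.

By the PBW theorem, $P$ is free over $U(\n)$. Since the elements \eqref{CE} vanish in $C^+$, there is a well-defined linear map
$$\kappa:\n P\to C^+,\qquad\kappa(xp)=x\otimes\pi(p)\quad(x\in\n,\ p\in P).$$
It satisfies $\partial\kappa=\pi$ and $\kappa(\n I)=0$.

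\begin{lemma}\label{kappa}
For $r,p\in P$ and $n\leq-2$, we have $r_np\in\n P$ and $\kappa(r_np)=\pi(r)\otimes u^n\otimes\pi(p)$. In particular, $\kappa(r_np)=0$ if $r\in I$.
\end{lemma}
\begin{proof}
We induct on the length of $r$. The case $r=\one$ is (R1). Let $r=a_{-1}s$, where $a\in V$, the element $s\in P$ is shorter, and the product is taken in $P$. Apply the Jacobi identity of $P$ with the function $g$ of \eqref{composite}. It expresses $r_np$ through the modes of index at most $-2$ of $a$, of $s$, and of the $a_js$ with $j\geq0$. The assertion is known for all of these. Applying $\kappa$ gives the right side of \eqref{composite} with $c=\pi(s)$ and $b=\pi(p)$.
\end{proof}

\begin{lemma}\label{Casimir}
There are a nonzero polynomial $\varphi$ and an operator $\Gamma$ on $P$ such that
$$(\varphi(L(0))-\Gamma)\,I\subset\n I ,$$
and $\Gamma$ is a finite sum of products $y\,i_k$ with $y\in U$, $i\in I$ and $k\in\Z$.
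\end{lemma}
\begin{proof}
Consider the right $U$-module $G=U/\n U$, with generator $x_0$. Moving a mode $a_n$ to the left past a fixed element of $U$ changes its index by a bounded amount. So each $x\in G$ is killed by all modes of sufficiently negative index.

The anti-involution $Y(a,z)\mapsto Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})$ of $\mathfrak L$ fixes $L(0)$ and turns $G$ into a smooth left $U$-module, hence into a $P$-module. The opposite vertex operators of this module (see \cite[Section 5.2]{FHL}) define right operators $x\mapsto xr_n$ for all $r\in P$. They extend the given right action, and the Jacobi identity gives
$$x(a_{-1}r)_n=\sum_{j<0}(xa_j)r_{n-1-j}+\sum_{j\geq0}(xr_{n-1-j})a_j ,$$
where both sums are finite. Induction on the length of $r$ now shows that
\begin{equation}\label{balanced}
xr_n\otimes p=x\otimes r_np\quad\text{in } G\otimes_UI=I/\n I\qquad(x\in G,\ r\in P,\ p\in I).
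\end{equation}

The quotient of $G$ by the span of the vectors $xi_k$ with $i\in I$ is a $V$-module. By (F1), some nonzero polynomial in $L(0)$ kills the image of $x_0$ in it. Thus $x_0\varphi(L(0))$ is a finite sum of vectors $(x_0y)i_k$. Let $\Gamma$ be the corresponding sum of the operators $y\,i_k$, and apply \eqref{balanced}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Lemma \ref{reduce}, it suffices to show that $\partial$ is injective on $C^+$ in large degrees. Put
\begin{align*}
G_n&=\mathrm{span}\{a_kp: a\in V,\ p\in P,\ k\leq-n\},\\
H_n&=\mathrm{span}\{a_ki,\ i_kp: a\in V,\ i\in I,\ p\in P,\ k\leq-n\}.
\end{align*}
For $a\in V$ and $i\in I$, the commutator formula gives
$$a_kG_n\subset G_{n-|k|},\qquad i_kG_n\subset H_{n-|k|},\qquad a_kH_n\subset H_{n-|k|}.$$
There are only finitely many $x_l$, and $\Gamma$ is a finite sum. So we can fix $n\geq2$ such that $\Gamma x_lG_n\subset H_2$ for all $l$. By Lemma \ref{kappa}, we have $H_2\subset\n P$ and $\kappa(H_2)=0$.

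Let $c\in C^+$ be homogeneous of large degree $N$, with $\partial c=0$. By Lemma \ref{few-modes} and (F2), we can write $c=\sum_lx_l\otimes b_l$ with $b_l\in C_n(V)$. Hence $c=\kappa(p)$ for some $p\in\sum_lx_lG_n$ of weight $N$. Since $\pi(p)=\partial c=0$, we have $p\in I$. By Lemma \ref{Casimir},
$$\varphi(N)p\in\Gamma p+\n I\subset H_2 .$$
Therefore $\varphi(N)c=0$. As $\varphi(N)\neq0$ for large $N$, we get $c=0$.
\end{proof}

\subsection{Bounded denominators}

\begin{cor}\label{bounded}
Let $\Phi:C^e(A)\to\C((q))$ be $\cO$-linear. Then there are an $\cO$-linear map $\Lambda:\cO\otimes V\to\C((q))$ and $\nu\in\N$ such that $\Phi-\Lambda\partial$ takes values in $q^{-\nu}\C[[q]]$.
\end{cor}
\begin{proof}
Identify $F_1^e$ with $\cO\otimes F_1^c$ by matching $1$ with $1$ and $\wp^{(j)}$ with $(u^{-2})^{(j)}$. This grades $A\otimes F_1^e\otimes V$. The products $a[j]b$ and the operator $D+\dd$ differ from $a_jb$ and $D$ by terms of lower weight. A monomial in the functions $\wp^{(j)}$ of $u,v,u-v$ and in $Z^e$ differs from the corresponding cuspidal monomial by terms of higher total degree in $u,v$. Hence the elliptic $\partial$ is the cuspidal $\partial$ plus terms of lower degree. For the same reason, each homogeneous cuspidal relation becomes an elliptic relation after adding terms of lower degree.

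Let $N_0$ be such that Theorem \ref{finite} holds in all degrees above $N_0$. For each $b$ in a homogeneous basis of $\coprod_{N>N_0}V_{(N)}$, choose a homogeneous cuspidal chain $c_b$ with boundary $b$, and view it as an elliptic chain. By induction on the degree, $C^e(A)$ is spanned over $\cO$ by the $c_b$ and by finitely many chains of degree at most $N_0$. The elements $\partial c_b$, together with a basis of $\coprod_{N\leq N_0}V_{(N)}$, form an $\cO$-basis of $\cO\otimes V$. So we can choose $\Lambda$ with $\Lambda(\partial c_b)=\Phi(c_b)$ for all $b$. The image of $\Phi-\Lambda\partial$ is then a finitely generated $\cO$-submodule of $\C((q))$.
\end{proof}

\section{The trace cocycle and its derivative}

\subsection{Fourier expansions}
Put $h(z)=z/(1-z)^2$. We have the classical expansions
\begin{align}
\wp(u)&=\frac{E_2}{12}+\sum_{n\in\Z}h(q^nz)=\frac{E_2}{12}+h(z)+\sum_{n\geq1}\frac{nq^n}{1-q^n}(z^n+z^{-n}),\label{wp}\\
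\zeta(u)&=-\frac{E_2}{12}u+\frac12+\frac1{z-1}-\sum_{n\geq1}\frac{q^n}{1-q^n}(z^n-z^{-n}).\nonumber
\end{align}
They give inclusions $F_1^e\subset\cR_1[[q]]$ and $F_2^e\subset\cR_2[[q]]$, compatible with the expansions \eqref{expansions}. They also show that
\begin{equation}\label{Z}
Z^e\in\frac{w}{z-w}+(\cR_1\otimes\cR_1)[[q]].
\end{equation}
We write $\iota_{z,w,1}$ for expansion in the region $|z|>|w|>1$, applied to each coefficient of $q$, and similarly for other orderings. The symbol $\CT$ denotes the constant term in $z$ and $w$.

\subsection{The trace cocycle}
For $a\in A$, define operator series $X(a,z)$ and $X_1(a,z)$ on $V$ by
$$Y^t(z^{\dd}a,z)b=X(a,z)b+tX_1(a,z)b\qquad(b\in V\subset A).$$
Then $X(a,z)=Y(z^\dd\bar a,z)$, $X_1(\one,z)=0$ and $X_1(t,z)=1_V$. For $f\in F_1^e$ and $b\in V$, set
$$\Psi(a\otimes f\otimes b)=\CT\,\tr_V\,(\iota_{z,1}f)\,X_1(a,z)Y(b,1)q^{\dd}\ \in\C[[q]].$$
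Each coefficient of $q$ is a finite sum. This is the trace functional of \cite{EH} for the self-extension $0\to V\to A\to V\to0$ of $A$-modules. The next proposition is due to those authors; we prove it in the form needed here.

\begin{prop}\label{trace}
The map $\Psi$ factors through $C^e(A)$.
\end{prop}
\begin{proof}
Relation (R1) is clear, and (R2) follows from $X_1((D+\dd)a,z)=z\frac{d}{dz}X_1(a,z)$. For (R3), abbreviate
$$X^a=X(a,z),\qquad X^c=X(c,w),\qquad Y^b=Y(b,1),\qquad\langle G\rangle=\CT\,\tr_VGq^\dd,$$
and define $X^a_1,X_1^c$ likewise. The coefficient of $t$ in the Jacobi identity of $A$ gives
\begin{align}
\sum_j\Psi(a[j]c\otimes g_j^0\otimes b)={}&\big\langle(\iota_{z,w,1}g)X_1^aX^cY^b-(\iota_{w,z,1}g)X^cX_1^aY^b\big\rangle\label{line1}\\
&-\big\langle(\iota_{w,z,1}g)X_1^cX^aY^b-(\iota_{z,w,1}g)X^aX_1^cY^b\big\rangle.\label{line2}
\end{align}

Write $\iota_{w,z,1}g=\sum g_{i,n,k}z^iw^nq^k$. Let a subscript $(n)$ denote the component of an operator that lowers weights by $n$. The second trace in \eqref{line1} is the sum over $i,n,k,N$ of
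$$g_{i,n,k}\,q^{k+N}\tr_{V_{(N)}}X^c_{(n)}X^a_{1,(i)}Y^b_{(-i-n)}
=g_{i,n,k}\,q^{k-n}q^{N+n}\tr_{V_{(N+n)}}X^a_{1,(i)}Y^b_{(-i-n)}X^c_{(n)}.$$
For fixed $k$ and $N$ only finitely many terms are nonzero, because $n$ and $i+n$ are bounded above and must be at least $-N$.

The series $\iota_{w,z,1}g$ is the Laurent expansion of $g$ in $1<|z|<|w|<|q|^{-1}$. Since $g$ is invariant under $w\mapsto w/q$, the series $\sum g_{i,n,k}z^iw^nq^{k-n}$ is its Laurent expansion in $|qz|<|w|<1<|z|$. That expansion is $\iota_{z,1,w}g$. So the right side of \eqref{line1} equals
$$\Big\langle X_1^a\big((\iota_{z,w,1}g)X^cY^b-(\iota_{z,1,w}g)Y^bX^c\big)\Big\rangle
=\sum_j\Psi(a\otimes g^1_j\otimes\bar c[j]b),$$
where we applied the Jacobi identity of $V$ to each coefficient of $z^iq^k$. Exchanging $(a,z)$ and $(c,w)$ shows that \eqref{line2} equals $-\sum_j\Psi(c\otimes g_j^2\otimes\bar a[j]b)$.
\end{proof}

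Put $\chi(b)=\tr_VY(b,1)q^\dd$. Its constant term is $\chi_0(b)=\langle\one',Y(b,1)\one\rangle$, where $\one'$ extracts the coefficient of $\one$. By \eqref{wp},
\begin{equation}\label{Psi-t}
\Psi(t\otimes1\otimes b)=\chi(b),\qquad\Psi(t\otimes\wp\otimes b)=\frac{E_2}{12}\chi(b).
\end{equation}

\subsection{A cocycle on the cylinder}

\begin{prop}\label{cylinder}
There are $m\geq1$ and a linear map $\psi:A\otimes\cR^{(m)}\otimes V\to\C$ with the following properties. The relations are formed with the products $a[j]$ and with $D+\dd$.
\begin{enumerate}[leftmargin=*]
\item The map $\psi$ kills (R1) and (R2) for $f\in\cR^{(m)}$. It kills (R3) for
$$g=f_1(z)f_2(w)\quad\text{and}\quad g=f_1(z)f_2(w)\frac{w}{z-w},\qquad f_1,f_2\in\cR^{(m)}.$$
\item If $F\in\cR_1$ and $F'\in\cR^{(m)}$, then $\psi(t\otimes F'\otimes b)=(F|_{z=0}-F|_{z=\infty})\,\chi_0(b)$.
\end{enumerate}
\end{prop}

The coefficients of the three expansions of these functions $g$ lie in $\cR^{(m)}$, so (1) makes sense.

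\begin{proof}
The series $E_2$ is transcendental over $\C(E_4,E_6)$; see \cite[Section 5.3]{Za}. So the field $\C((q))$ has a derivation $\sigma$ with $\sigma(\cO)=0$ and $\sigma(E_2)=12$. No continuity of $\sigma$ is required. The composite $\sigma\Psi$ is an $\cO$-linear map on $C^e(A)$. By Corollary \ref{bounded}, some map $\Phi=\sigma\Psi-\Lambda\partial$ takes values in $q^{-\nu}\C[[q]]$.

For $i=1,2$, let $\widehat F_i\subset\cR_i[[q]]$ be the $\C[[q]]$-span of $F_i^e$. Put $\hat h=\wp-E_2/12$. The elements $1,\hat h,\hat h',\hat h'',\dots$ span $\widehat F_1$, and their reductions modulo $q$ are linearly independent. So they form a basis, and
\begin{equation}\label{saturated}
\widehat F_1\cap q^{\nu+1}\cR_1[[q]]=q^{\nu+1}\widehat F_1 .
\end{equation}
Extend $\Phi$ to a $\C[[q]]$-linear map on $A\otimes\widehat F_1\otimes V$. It still takes values in $q^{-\nu}\C[[q]]$, and it kills the relations formed from $\widehat F_1$ and $\widehat F_2$. Since $\partial(t\otimes f\otimes b)=0$, formula \eqref{Psi-t}, the Leibniz rule for $\sigma$ and (R2) give
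\begin{equation}\label{Phi-t}
\Phi(t\otimes\hat h\otimes b)=\chi(b),\qquad\Phi(t\otimes\hat h^{(j)}\otimes b)=0\quad(j\geq1).
\end{equation}

Call $f\in\cR_i$ \emph{admissible} if it is congruent modulo $q^{\nu+1}$ to some $\hat f\in\widehat F_i$. For admissible $f\in\cR_1$, define $\psi(a\otimes f\otimes b)$ to be the coefficient of $q^0$ in $\Phi(a\otimes\hat f\otimes b)$. By \eqref{saturated}, this does not depend on the choice of $\hat f$. Congruences are preserved by differentiation and by the expansions \eqref{expansions}. Hence $\psi$ kills all relations formed from admissible functions.

The derivatives $h^{(j)}$ span $\cR^{(1)}$, since $h^{(j)}$ has a pole of order $j+2$ at $z=1$. If $f=\sum c_jh^{(j)}$ lies in $\cR^{(\nu+1)}$, then \eqref{wp} gives
$$\sum_jc_j\hat h^{(j)}=\sum_{n\in\Z}f(q^nz)\equiv f\pmod{q^{\nu+1}}.$$
So the elements of $\cR^{(\nu+1)}$ are admissible, and so are their products $f_1(z)f_2(w)$. By \eqref{Z}, the difference $Z^e-w/(z-w)$ is congruent modulo $q^{\nu+1}$ to a finite sum of terms $q^k\phi_1(z)\phi_2(w)$ with $\phi_1,\phi_2\in\cR_1$. Choose $m>\nu$ so large that multiplication by each of these $\phi_1,\phi_2$ maps $\cR^{(m)}$ into $\cR^{(\nu+1)}$. Then $f_1(z)f_2(w)w/(z-w)$ is admissible for $f_1,f_2\in\cR^{(m)}$. This proves (1).

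For (2), write $F'=\sum c_jh^{(j)}$. By \eqref{Phi-t} we have $\psi(t\otimes F'\otimes b)=c_0\chi_0(b)$. Since $h$ is the $u$-derivative of $(1-z)^{-1}$, we have $c_0=F|_{z=0}-F|_{z=\infty}$.
\end{proof}

\section{Construction of the splitting}

\subsection{A freely generated cover}
We now cover $A$ by a freely generated vertex algebra, on which $\psi$ becomes a coboundary. The letters $P$, $\pi$ and $I$ are reassigned for this purpose.

Let $O=\C[y,Dy,D^2y,\dots]$ be the commutative vertex algebra with $\wt y=0$. Let $O_+$ be its ideal of polynomials without constant term. The ideal $L=A\otimes O_+$ of $A\otimes O$ is an $\N$-graded Lie conformal algebra. The operator $D$ is injective on $O_+$. Looking at the component of lowest weight in the factor $A$, we see that it is injective on $L$. So $L$ has a homogeneous $\C[D]$-basis $S$, which is also a $\C[D+\dd]$-basis.

Setting $y=1$ and $D^ky=0$ for $k\geq1$ defines a surjective homomorphism $L\to A$. It extends to a graded homomorphism of vertex algebras
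$$\pi:P=P(L)\to A .$$
Write $\bar p$ for the image of $p\in P$ in $V$, and put
$$I=\ker(P\to A),\qquad J=\ker(P\to V),\qquad\tau=t\otimes y\in P_{(0)} .$$
Then $\pi(\tau)=t$ and $D\tau\in I$. Moreover, $\tau$ is central in $P$, because $\tau_jL=0$ for $j\geq0$.

\begin{lemma}\label{lambda}
There is $\lambda\in P^*$ such that
\begin{equation}\label{lambda-eq}
\lambda(r[f]p)=\psi(\pi(r)\otimes f\otimes\bar p)
\end{equation}
whenever $p\in P$, the element $r\in P$ has length at most $l$, and $f\in\cR^{((l+1)m)}$.
\end{lemma}
\begin{proof}
Let $\fa$ be the quotient of $L\otimes\cR^{(m)}$ by the elements $(D+\dd)a\otimes f+a\otimes f'$. It is a Lie algebra under
$$[a\otimes f_1,c\otimes f_2]=\sum_{j\geq0}a[j]c\otimes\frac{f_1^{(j)}f_2}{j!},$$
and it acts on $P$ by the operators $a[f]$. It has the basis $s\otimes z^m(z-1)^{-k}$, where $s\in S$ and $k\geq2m$. This basis element acts as $s_{-k}$ plus operators that raise weights by less. By the PBW theorem, $P$ is therefore free over $U(\fa)$, on the ordered monomials in the $s_{-k}$ with $1\leq k<2m$.

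By Proposition \ref{cylinder}(1), the right side of \eqref{lambda-eq} defines a functional on $\fa\otimes P$ that kills the elements \eqref{CE}. It descends to $\fa P$, and we let $\lambda$ be any extension to $P$. Then \eqref{lambda-eq} holds for $r\in L$ and $f\in\cR^{(m)}$.

Now we induct on $l$. For $r=\one$ both sides vanish. Let $l\geq1$. Modulo shorter elements, we may assume that $r=a[-1]s$, with $a\in L$ and $s$ of length at most $l-1$. Write $f=h^mf_2$ with $f_2\in\cR^{(lm)}$, and take $g=h(z)^mf_2(w)w/(z-w)$. Then $g^0_{-1}=f$, $g_j^1\in\cR^{(m)}$ and $g_j^0,g_j^2\in\cR^{(lm)}$. The Jacobi identity gives
$$r[f]p=\sum_j\big(a[g_j^1]\,s[j]p-s[g_j^2]\,a[j]p\big)-\sum_{j\geq0}(a[j]s)[g_j^0]\,p .$$
Formula \eqref{lambda-eq} is known for every term on the right. Since $\psi$ kills (R3) for this $g$, it holds for the left side too.
\end{proof}

\subsection{Two modules of functionals}
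Inside $P[\varepsilon]/(\varepsilon^2)$, consider the vertex subalgebra $B=P\oplus\varepsilon I$ and the $B$-module $P\oplus\varepsilon J$. Lemma \ref{regular-rep} gives a $B$-module
$$\cD(P\oplus\varepsilon J)=\cN\oplus\cQ .$$
Here $\cN=\cD(P)$. The space $\cQ$ consists of the $\mu\in J^*$ such that, for each $r\in P$ and $i\in I$, we have $\mu(r[f]J)=0$ and $\mu(i[f]P)=0$ for all $f$ vanishing to sufficiently high order at $0$ and $\infty$. By Lemma \ref{lambda}, the restriction $\lambda|_J$ lies in $\cQ$.

The algebra $P$ preserves $\cN$ and $\cQ$. For $i\in I$, the series $Y(\varepsilon i,z)$ kills $\cN$ and maps $\cQ$ to $\cN((z))$. We denote its restriction to $\cQ$ by $\mathcal Y(i,z)$. Restriction from $P$ to $J$ is a homomorphism of $P$-modules $\rho:\cN\to\cQ$. The definition of the action gives
\begin{equation}\label{crossed}
\rho\,\mathcal Y(i,z)=Y(i,z)\ \text{ on }\cQ,\qquad\mathcal Y(i,z)\rho=Y(i,z)\ \text{ on }\cN\qquad(i\in I),
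\end{equation}
since both sides of each identity come from the series $\mu(Y(i,z-1)p)$. In particular, $\cQ/\rho\cN$ is an $A$-module. The ideal $J$ acts by zero on $\ker\rho$, so $\ker\rho$ is a $V$-module.

Sending $b\in V$ to the functional $p\mapsto\langle\one',Y(\bar p,1)b\rangle$ defines a homomorphism $V\to\ker\rho$, by rationality and associativity of vertex operators. It sends $\one$ to $\chi_0$, viewed as a functional on $P$. It is injective because $V$ is simple. By (F1), there is a homomorphism of $V$-modules
\begin{equation}\label{projection}
\mathrm{pr}:\ker\rho\to V,\qquad\mathrm{pr}(\chi_0)=\one .
\end{equation}

Choose $\Omega\in P$ with $\pi(\Omega)=\tilde\omega$, where $\tilde\omega$ is as in Lemma \ref{omega}. Let $\ell$ denote the operator $\Omega_0$ on $\cN\oplus\cQ$. Put
$$\gamma=\Res_z\mathcal Y(D\tau,z):\cQ\to\cN .$$

\begin{lemma}\label{xi}
There are $\xi\in\cQ$ and $\vartheta\in\cN$ such that $\gamma\xi=\chi_0$ and $\ell\xi=\rho\vartheta$.
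\end{lemma}
\begin{proof}
We first compute $\gamma(\lambda|_J)$. Fix $p\in P$, and let $R(z)$ be the rational function with expansion $\lambda(Y(D\tau,z-1)p)$. Choose $F\in\cR_1$ such that $F-1$ vanishes to high order at $0$ and $F$ vanishes to high order at $\infty$. The residue theorem, Lemma \ref{lambda} and Proposition \ref{cylinder}(2) give
$$\gamma(\lambda|_J)(p)=\Res_{z=0}FR\,dz=-\Res_{z=1}FR\,dz=-\lambda\big((D\tau)[F]p\big)=\lambda(\tau[F']p)=\chi_0(\bar p).$$

Since $D\tau$ is central, $\gamma$ commutes with the action of $P$. Since $(D\tau)_0=0$ on every $P$-module, \eqref{crossed} gives $\gamma\rho=0$ and $\rho\gamma=0$. So $\gamma$ induces a homomorphism of $A$-modules $\cQ/\rho\cN\to\ker\rho$ whose image contains $\chi_0$. By Lemma \ref{projective}, the composite $A\to V\to\ker\rho$ lifts to a homomorphism $A\to\cQ/\rho\cN$. Let $\xi\in\cQ$ represent the image of $\one$. Then $\gamma\xi=\chi_0$. Finally $\ell\xi\in\rho\cN$, because $\tilde\omega_0\one=0$.
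\end{proof}

\subsection{The derivation}
The operator $\theta=D-\Omega_0$ is a derivation of all the products of $P$, and $\theta P\subset I$. So $a\mapsto a-\varepsilon\theta a$ is a homomorphism $P\to B$. It gives a second $P$-module structure on $\cN\oplus\cQ$, namely
$$\widehat Y(a,z)(\mu_0,\mu_1)=\big(Y(a,z)\mu_0-\mathcal Y(\theta a,z)\mu_1,\ Y(a,z)\mu_1\big).$$
Put $\nabla=\ell-d/dz$. The commutator formula gives
\begin{equation}\label{nabla}
[\nabla,Y(a,z)]=-Y(\theta a,z),\qquad[\nabla,\mathcal Y(i,z)]=-\mathcal Y(\theta i,z)\qquad(a\in P,\ i\in I).
\end{equation}

For a pair $\mu=(\mu_0,\mu_1)\in\cN((z))\oplus\cQ((z))$, set
$$\mathrm{res}_z\,\mu=\Res_ze^{-z\ell}\mu_0 .$$
Call the pair \emph{closed} if $\rho\mu_0=\nabla\mu_1$. Since $e^{-z\ell}\nabla=-\frac d{dz}\circ e^{-z\ell}$, the map $\Res_ze^{-z\ell}$ kills the image of $\nabla$. Hence $\mathrm{res}_z\,\mu\in\ker\rho$ for every closed $\mu$.

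\begin{lemma}\label{closed}
Let $\mu(w)$ be a closed pair in the variable $w$. For $a\in P$ and $k\in\Z$,
$$\mathrm{res}_w\Res_z(z-w)^k\,\widehat Y(a,z)\mu(w)=a_k\,\mathrm{res}_w\,\mu ,$$
where $(z-w)^k$ is expanded in nonnegative powers of $w$.
\end{lemma}
\begin{proof}
In this proof $\nabla=\ell-d/dw$. Consider the operator-valued power series
$$\alpha(w)=\Res_z(z-w)^kY(a,z),\qquad\beta(w)=\Res_z(z-w)^k\mathcal Y(\theta a,z).$$
By \eqref{nabla}, integration by parts and \eqref{crossed}, we have $[\nabla,\alpha]=-\beta\rho$ on $\cN((w))$.

Put $c=\mathrm{res}_w\,\mu\in\ker\rho$. The series $e^{-w\ell}\mu_0-w^{-1}c$ has zero residue, so it is a derivative. Thus
$$\mu_0=\nabla G+w^{-1}e^{w\ell}c\quad\text{for some }G\in\cN((w)).$$
Closedness gives $\nabla(\mu_1-\rho G)=0$. Hence $\mu_1=\rho G+e^{w\ell}x$ for some $x\in\cQ$. It follows that
$$\alpha\mu_0-\beta\mu_1=\nabla(\alpha G)+w^{-1}\alpha e^{w\ell}c-\beta e^{w\ell}x .$$
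Apply $\Res_we^{-w\ell}$. The first term gives zero, and so does the third, which is a power series. The second gives $\alpha(0)c=a_kc$.
\end{proof}

For $a\in P$, the pair $\widehat Y(a,z)(\vartheta,\xi)$ is closed. Indeed, by \eqref{crossed} and \eqref{nabla},
$$\rho\big(Y(a,z)\vartheta-\mathcal Y(\theta a,z)\xi\big)=Y(a,z)\ell\xi-Y(\theta a,z)\xi=\nabla Y(a,z)\xi .$$
So we may define
$$\delta:P\to\ker\rho,\qquad\delta(a)=\mathrm{res}_z\,\widehat Y(a,z)(\vartheta,\xi).$$

\begin{prop}\label{derivation}
We have $\delta(I)=0$ and $\delta(\tau)=-\chi_0$. For $a,b\in P$ and $k\in\Z$,
\begin{equation}\label{Leibniz}
\delta(a_kb)=a_k\delta(b)-\sum_{j\geq0}(-1)^{k+j}\frac{\ell^j}{j!}\,b_{k+j}\delta(a).
\end{equation}
\end{prop}
\begin{proof}
Let $i\in I$. By \eqref{crossed} we have $Y(i,z)\vartheta=\mathcal Y(i,z)\ell\xi$. By \eqref{nabla}, the first component of $\widehat Y(i,z)(\vartheta,\xi)$ is then $\nabla\mathcal Y(i,z)\xi$. Hence $\delta(i)=0$.

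Since $\tau$ is central, $\theta\tau=D\tau$. Write $\mathcal Y(D\tau,z)\xi=\sum_nc_nz^{-n-1}$, so that $c_0=\gamma\xi=\chi_0$. We have
$$\frac d{dz}Y(\tau,z)\vartheta=Y(D\tau,z)\vartheta=\mathcal Y(D\tau,z)\ell\xi=\ell\,\mathcal Y(D\tau,z)\xi .$$
Thus $(n+1)\tau_n\vartheta=-\ell c_{n+1}$, and
$$\delta(\tau)=\sum_{n\geq0}\frac{(-\ell)^n}{n!}(\tau_n\vartheta-c_n)
=\sum_{n\geq0}\Big(\frac{(-\ell)^{n+1}}{(n+1)!}c_{n+1}-\frac{(-\ell)^n}{n!}c_n\Big)=-c_0 .$$

For \eqref{Leibniz}, apply the iterate formula
$$\widehat Y(a_kb,w)=\Res_z\Big((z-w)^k\widehat Y(a,z)\widehat Y(b,w)-(-w+z)^k\widehat Y(b,w)\widehat Y(a,z)\Big)$$
to $(\vartheta,\xi)$ and take $\mathrm{res}_w$. By Lemma \ref{closed}, the first term gives $a_k\delta(b)$. For the second term, let $H\in\cN((w))((z))$ be the first component of $\widehat Y(b,w)\widehat Y(a,z)(\vartheta,\xi)$. Using $e^{-w\ell}=e^{(z-w)\ell}e^{-z\ell}$, we get
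$$\Res_w\Res_ze^{-w\ell}(-w+z)^kH=\sum_{j\geq0}(-1)^{k+j}\frac{\ell^j}{j!}\Res_ze^{-z\ell}\Res_w(w-z)^{k+j}H .$$
The sum is finite, because an element of $\cN((w))((z))$ has only finitely many terms in which both exponents are negative. By Lemma \ref{closed} with the variables exchanged, the double residue on the right is $b_{k+j}\delta(a)$.
\end{proof}

\subsection{Summary and remarks}
We can now prove the main theorem.

\begin{thm}\label{main}
Let $V$ be a rational, $C_2$-cofinite vertex operator algebra of CFT type. Then every first-order deformation of $V$ is trivial, that is,
$$H^2_{1/2}(V,V)=0 .$$
\end{thm}
\begin{proof}
Let $A$ be a first-order deformation, and let $\mathrm{pr}$ be the map \eqref{projection}. By Proposition \ref{derivation}, the map $-\mathrm{pr}\circ\delta$ descends to a map $\eta:A\to V$ with $\eta(t)=\one$. The map $\mathrm{pr}$ intertwines $\ell$ with $D$. By skew-symmetry in $V$, formula \eqref{Leibniz} therefore becomes $\eta(a_kb)=\bar a_k\eta(b)+\eta(a)_k\bar b$. Lemma \ref{criterion} shows that $A$ is trivial.
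\end{proof}

\begin{rema}
Complete reducibility is used in two places: in Lemma \ref{projective}, which provides $\xi$, and in the choice of $\mathrm{pr}$. Sections 4 and 5 use only the conformal vector, (F2), and the local finiteness of $L(0)$ on $V$-modules.
\end{rema}

Rigidity has an arithmetic consequence. We obtain it by the Kodaira--Spencer argument familiar from algebraic geometry; compare \cite{Bu}.

\begin{cor}\label{number-field}
Let $V$ be as in Theorem \ref{main}. Then $V$ has a homogeneous basis in which all structure constants of $Y$ lie in one number field. There are only countably many such $V$, up to isomorphism of graded vertex algebras.
\end{cor}
\begin{proof}
Choose $N_1$ such that $V$ is strongly generated in weights at most $N_1$. Fix a homogeneous basis containing $\one$. Let $x\in\C^e$ be the finite list of structure constants that involve only weights at most $2N_1$. The group $G=\prod_{1\leq n\leq2N_1}GL(V_{(n)})$ acts on $\C^e$ by change of basis.

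Let $\sigma$ be a derivation of the field $\C$. Applying the ring homomorphism $c\mapsto c+t\sigma(c)$ to all structure constants gives a first-order deformation of $V$. It is trivial, so $\sigma(x)$ is tangent to the orbit $Gx$. Let $X$ be the smallest closed subvariety of $\C^e$ that is defined over $\overline\Q$ and contains $x$. Then $x$ is a generic point of $X$, and $T_xX$ consists of the vectors $\sigma(x)$. So the generic rank of the action map $G\times X\to\C^e$ is $\dim Gx$. Hence $Gx$ is open and dense in $\overline{GX}$. This variety is defined over $\overline\Q$, so $Gx$ contains a $\overline\Q$-point. After a change of basis, the coordinates of $x$ thus lie in a number field $K$.

Let $S$ consist of the basis vectors of weights $1,\dots,N_1$, and let $W$ be the $K$-span of the monomials in $S$. In weights at most $2N_1$, the monomials have coordinates in $K$ and span over $\C$. So in these weights $W$ is the $K$-span of the basis, and Lemma \ref{closure} applies. Thus $W$ is closed under all products, and $W_{(0)}=K\one$. Consider the functionals
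$$b\mapsto\langle\one',s^{(1)}_{n_1}\cdots s^{(p)}_{n_p}b\rangle,\qquad s^{(i)}\in S .$$
They are $K$-valued on $W$, and they separate the points of $V$ because $V$ is simple. Hence $K$-independent vectors of $W$ are $\C$-independent, and $V=\C\otimes_KW$.

Finally, the proof of Lemma \ref{closure} computes the values of these functionals on all words from $x$ alone. These values determine the linear relations among words, and hence determine $V$. There are only countably many possible $x$.
\end{proof}

\section{Examples}

\subsection{Rational vertex operator algebras}
Lattice VOAs, the moonshine module, the Virasoro minimal models and the affine VOAs of positive integral level are regular \cite{DLM}. So are the minimal series principal $W$-algebras \cite{A}. By Theorem \ref{main}, all of them are rigid. The same is true of every holomorphic, $C_2$-cofinite VOA of CFT type, at any central charge. For the integrable affine VOAs and the Virasoro minimal models, this recovers the results of \cite{LQ}, \cite{BN} and \cite{PR}.

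\subsection{Simple affine vertex algebras}
Let $\g$ be a finite-dimensional simple Lie algebra, with normalized invariant form $(\cdot,\cdot)$ and dual Coxeter number $h^\vee$. For $k\in\C$, let $L_k(\g)$ be the simple graded quotient of $V^k(\g)$. It is usually neither rational nor $C_2$-cofinite. Here a shorter trace argument is available. It is the computation behind Freudenthal's multiplicity formula, carried out over $\C[t]/(t^2)$.

\begin{thm}\label{affine}
If $L_k(\g)\neq V^k(\g)$, then $H^2_{1/2}(L_k(\g),L_k(\g))=0$.
\end{thm}
\begin{proof}
Put $V=L_k(\g)$. If $k=0$, then $V=\C$ and there is nothing to prove. Assume $k\neq0$, so that $V_{(1)}=\g$. Let $A$ be a nontrivial first-order deformation. We show that $V=V^k(\g)$.

The space $A_{(1)}$ is a Lie algebra under $a_0b$. By Levi's theorem, the projection $A_{(1)}\to\g$ has a section, and we identify $\g$ with its image. The pairing $a_1b\in A_{(0)}$ on $\g$ is invariant, so
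$$a_0b=[a,b],\qquad a_1b=K(a,b)\one,\qquad K=k+ct$$
for some $c\in\C$. By Theorem \ref{singular}(1), we have $c\neq0$.

Thus $A$ is a module of level $K$ over the affine Lie algebra of $\g$, with scalars in $R=\C[t]/(t^2)$. It is generated by $\one$, by Nakayama's lemma. Each $A_{(N)}$ is free over $R$, of rank $d_N=\dim V_{(N)}$. Let $\{x^i\}$ be an orthonormal basis of $\g$. The Sugawara commutation relations hold over $R$ and give
\begin{equation}\label{Sugawara}
2(K+h^\vee)\,\dd=\sum_ix^i_0x^i_0+2\sum_{n\geq1}\sum_ix^i_{-n}x^i_n ,
\end{equation}
since both sides kill $\one$ and have the same commutators with all modes of $\g$.

We take traces over $R$ on $A_{(N)}$. The subspace $tA_{(N)}$ has a $\g$-stable complement, so the trace of $\sum_ix_0^ix_0^i$ lies in $\C$. Put $T_n(N)=\sum_i\tr_{A_{(N)}}x^i_{-n}x^i_n$. By cyclicity of the trace,
$$T_n(N)=\sum_i\tr_{A_{(N-n)}}x^i_nx^i_{-n}=T_n(N-n)+nK\dim\g\cdot d_{N-n}.$$
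Hence $T_n(N)=nK\dim\g\sum_{j\geq1}d_{N-jn}$, where $d_N=0$ for $N<0$. The coefficient of $t$ in the trace of \eqref{Sugawara}, divided by $2c$, is therefore
$$Nd_N=\dim\g\sum_{n,j\geq1}n\,d_{N-jn}.$$
Together with $d_0=1$, this recursion says that
$$\sum_Nd_Nq^N=\prod_{n\geq1}(1-q^n)^{-\dim\g}.$$
The right side is the graded dimension of $V^k(\g)$. So $V=V^k(\g)$.
\end{proof}

The proof does not divide by $k+h^\vee$, so it includes the critical level. Combined with the computation for $V^k(\g)$ in \cite[Section 6.2]{KQ}, it gives the formula conjectured in \cite{LQ}:
$$\dim H^2_{1/2}(L_k(\g),L_k(\g))=\begin{cases}1&\text{if }L_k(\g)=V^k(\g),\\0&\text{if }L_k(\g)\neq V^k(\g).\end{cases}$$

\end{document}
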